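\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Jac}{\operatorname{Jac}}

\title[Density for circle packings]{Density and convergence for circle packings on complex projective structures}
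\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the complex projective structures on a closed surface of genus $g\geq 2$ that carry a circle packing with triangular interstices. We prove that they are dense in the space of all projective structures, and even in every $C^1$ submanifold of dimension at least $6g-6$, such as the space of projective structures on a given Riemann surface. An error $\eps$ is achieved with $O(\log(1/\eps))$ disks. Neither the dimension nor the rate can be improved. We also prove that every projective structure on a non-compact surface can be packed, and that the deformation spaces of Kojima, Mizushima and Tan converge to a fiber of the forgetful map as the nerve becomes fine.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Outline of the main results}

A family of round disks with disjoint interiors becomes rigid once all the gaps between the disks are triangles. By a theorem of Koebe \cite{Koebe}, each triangulation of the sphere is the tangency pattern, or nerve, of exactly one such packing up to M\"obius transformations. On a closed oriented surface $S$ of genus $g\geq2$, Thurston \cite{Thurston} showed that a triangulation determines both a hyperbolic metric and a packing. Only countably many hyperbolic metrics on $S$ can therefore be packed. Brooks \cite{Brooks1,Brooks2} proved that they are nevertheless dense in the Teichm\"uller space $\cT$; see also \cite{BS}. Together with the convergence of fine packings to conformal maps \cite{RS,HS2}, this is what makes circle packings a discrete model for Riemann surfaces.

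Round disks make sense for any complex projective structure. Kojima, Mizushima and Tan \cite{KMT,KMT2} began the study of which of these structures can be packed; see \cite{Kojima} for a survey. The space $\cC$ of projective structures on $S$ has dimension $12g-12$ and fibers over $\cT$. They conjectured that the space $\cC_\tau$ of packed structures with a given nerve $\tau$ projects homeomorphically to $\cT$. Schlenker and Yarmola \cite{SY} proved that this projection is proper, and Bonsante and Wolf \cite{BW} proved that $\cC_\tau$ is a manifold of dimension $6g-6$ immersed in $\cC$. Related results for circle patterns are in \cite{Lam,Schlenker}.

These works treat one nerve at a time. We let the nerve vary, and we neither use nor prove the conjecture.

\begin{question}\label{q:main}
Can every complex projective structure on $S$ be approximated by structures that can be packed? Can this be done without changing the complex structure? How many disks are needed?
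\end{question}

Brooks' theorem answers the first part for quasi-Fuchsian structures. His method deforms the discrete group generated by the holonomy and by the reflections in the circles. For a general structure there is no such discrete group: the developed disks overlap, and the holonomy itself may be dense in $\mathrm{PSL}(2,\bC)$.

Our first contribution, Theorem \ref{tm:main}, answers all three parts. The proof has four steps.
\begin{enumerate}
\item On the sphere, the cyclic chains of disks that can be filled with a given pattern form a submanifold of half dimension. The pattern can be chosen to make this submanifold transverse to prescribed subspaces.
\item Brooks' theorem on the sphere holds with an exponential rate.
\item Using (1), any projective surface can be packed exactly, except for one small interstice whose boundary locally determines the whole configuration.
\item This last interstice is filled using (1) and (2).
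\end{enumerate}
On a non-compact surface the last interstice can be pushed to infinity, so that no approximation is needed. This is our second contribution, Theorem \ref{tm:open}. The third, Theorem \ref{tm:limit}, identifies the limit of $\cC_\tau$ as $\tau$ becomes fine.

\subsection{Complex projective structures and round disks}

A \emph{complex projective structure} on a surface is given by charts in $\CP$ that differ locally by M\"obius transformations. It has a developing map and a holonomy representation. We write $f:\cC\to\cT$ for the forgetful map. Through the Schwarzian derivative, $f^{-1}(X)$ is an affine space over the holomorphic quadratic differentials on $X$, of real dimension $6g-6$. By theorems of Hejhal, Earle and Hubbard, the holonomy is a local diffeomorphism from $\cC$ to the character variety. See \cite{Dumas} for these facts.

A \emph{disk} will always be an embedded closed disk that is projectively equivalent to a closed round disk in $\CP$. A \emph{projective vector field} is a holomorphic vector field on $\CP$.

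\subsection{Circle packings}

\begin{definition}
A \emph{packing} is a locally finite family of disks with disjoint interiors. Its \emph{interstices} are the components of the complement of the disks. The packing is \emph{triangulated} if each interstice is projectively equivalent to the triangle between three mutually tangent disks in $\CP$. A projective structure is \emph{packable} if it carries a triangulated packing.
\end{definition}

The \emph{nerve} of a triangulated packing is the triangulation whose vertices, edges and faces correspond to the disks, tangency points and interstices. As in \cite{SY}, $\cC_\tau$ is the space of pairs $(\sigma,\cP)$ with $\sigma\in\cC$ and $\cP$ a triangulated packing of $\sigma$ with nerve isotopic to $\tau$, and $\Pi_1:\cC_\tau\to\cC$ is the first projection.

\subsection{A density result for circle packings}

Fix a Riemannian distance $d$ on $\cC$.

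\begin{theorem}\label{tm:main}
Let $N\subset\cC$ be a $C^1$ submanifold of dimension at least $6g-6$, and let $\sigma\in N$. There is a constant $C=C(N,\sigma)$ such that for each $\eps\in(0,1/2)$, some $\sigma'\in N$ with $d(\sigma,\sigma')\leq\eps$ carries a triangulated packing with at most $C\log(1/\eps)$ disks.
\end{theorem}

There is no genericity assumption on $N$. Taking $N$ to be a fiber of $f$ answers Question \ref{q:main}.

\begin{cor}
For every $X\in\cT$, the packable structures are dense in $f^{-1}(X)$. In particular they are dense in $\cC$.
\end{cor}

When $N$ is the Fuchsian locus, we recover Brooks' theorem with an exponential rate, which to our knowledge is new even in that case. The rate is reminiscent of Kenyon's logarithmic bound for tilings of rectangles by squares \cite{Kenyon}. One may also take for $N$ any component of the space of structures with holonomy in $\mathrm{PSL}(2,\bR)$.

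Theorem \ref{tm:main} is sharp in two ways.

\begin{prop}\label{pr:sharp}
\begin{enumerate}
\item Identify $\cC$ with $\bR^{12g-12}$ by a diffeomorphism. If $N$ is a $C^1$ submanifold of dimension less than $6g-6$, then almost every translate of $N$ contains no packable structure.
\item There is $c=c(g)>0$ such that for almost every Fuchsian $\sigma$ and all small $\eps$, any triangulated packing of a Fuchsian structure within $\eps$ of $\sigma$ has at least $c\log(1/\eps)$ disks.
\end{enumerate}
\end{prop}

On non-compact surfaces there is no obstruction.

\begin{theorem}\label{tm:open}
Every complex projective structure on a connected non-compact surface without boundary is packable.
\end{theorem}

Thus any $\sigma\in\cC$ becomes packable after one point of $S$ is removed. For the uniformizing structures of Riemann surfaces of finite type, Theorem \ref{tm:open} is due to Williams \cite{Williams}. Bishop and Rempe \cite{BR} proved an analogous statement for equilateral triangulations of Riemann surfaces.

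\subsection{A convergence result for spaces of circle packings}

A triangulation $\tau$ is often viewed as a discrete conformal structure. The space $\cC_\tau$ should then be a discrete version of the space of projective structures on one Riemann surface. This is indeed the case.

\begin{theorem}\label{tm:limit}
Let $\tau_n$ be simplicial triangulations of $S$, and let $X_n\in\cT$ be the hyperbolic structure packed with nerve $\tau_n$. Suppose that $X_n\to X$ and that the largest radius of these packings tends to $0$. Then $\Pi_1(\cC_{\tau_n})$ converges to $f^{-1}(X)$. That is, every accumulation point of a sequence $\sigma_n\in\Pi_1(\cC_{\tau_n})$ lies in $f^{-1}(X)$, and every point of $f^{-1}(X)$ is the limit of such a sequence.
\end{theorem}

No bound on the degrees of the vertices is assumed. The proof, in Section \ref{sc:limit}, is independent of the other sections. It combines the method of He and Schramm \cite{HS2} with the properness theorem of \cite{SY} and a degree argument.

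\section{Necklaces and their fillings}\label{sc:necklaces}

In this section and the next, all packings lie in $\CP$.

\subsection{A review of reflection groups}

Given a packing $\cP$, let $\Omega_\cP$ be the union of its interstices and $G_\cP$ the group generated by the reflections in its circles. The orientation-preserving subgroup of $G_\cP$ is a geometrically finite Kleinian group, so the following classical results apply \cite{Ahlfors,AB,Marden}. See \cite{Brooks1,HL} for their use with packings.

\begin{theorem}\label{tm:ab}
\begin{enumerate}
\item The translates of $\Omega_\cP$ under $G_\cP$ are disjoint, and their union has full measure. Hence a bounded Beltrami coefficient $\mu$ on $\Omega_\cP$ has a unique invariant extension $\mu^\cP$ to $\CP$. If $\|\mu\|_\infty<1$, a quasiconformal map with coefficient $\mu^\cP$ sends $\cP$ to a packing.
\item Suppose that a homeomorphism of $\CP$ sends $\cP$ to a packing $\cP'$ and is quasiconformal on $\Omega_\cP$. Then its restriction to $\Omega_\cP$ extends to a quasiconformal map of $\CP$ conjugating $G_\cP$ to $G_{\cP'}$.
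\end{enumerate}
\end{theorem}

The derivative at $t=0$ of a normalized solution with coefficient $t\mu^\cP$ is a vector field $v$ with $\bar\partial v=\mu^\cP$. It belongs to $W^{1,p}$ for all $p<\infty$, with norm controlled by $\|\mu\|_\infty$. Along each circle of $\cP$, it is the sum of a projective vector field and a field tangent to the circle.

An \emph{$\eps$-perturbation} of a packing $\cE$ is a packing $h(\cE)$, where $h$ is a homeomorphism of $\CP$ moving each point a spherical distance at most $\eps$.

\begin{theorem}[Brooks \cite{Brooks1,Brooks2}]\label{tm:brooks}
Every packing $\cE$ is contained in a packing whose interstices are triangles and quadrilaterals. For every $\eps>0$, some $\eps$-perturbation of $\cE$ is contained in a triangulated packing.
\end{theorem}

\subsection{Necklaces and leaves}

\begin{definition}
A \emph{necklace} is a cyclic sequence of $k\geq4$ disks in which consecutive disks are tangent and the other pairs are disjoint. It has an \emph{inner} interstice $I$, to the left of the sequence, and an \emph{outer} interstice $O$. A packing \emph{over} the necklace is obtained by adding disks contained in $\overline I$. It is a \emph{filling} if all its interstices other than $O$ are triangles. It is a \emph{decoration} if the added disks are pairwise disjoint and contained in $I$.
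\end{definition}

\begin{lemma}\label{lem:elementary}
\begin{enumerate}
\item In an infinitesimal motion of a disk, the normal velocity can be prescribed freely at any three boundary points.
\item A projective vector field tangent to three consecutive circles of a necklace is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The normal velocities of the unit circle are the functions $a+b\cos\theta+c\sin\theta$, which gives (1). For (2), make the first and third circles concentric. The field is then a rotation about their center, and a non-zero rotation moves the second circle.
\end{proof}

The linearized tangency equation of two disks says that their normal velocities at the point of contact add up to zero. By (1), these equations are independent when each disk has at most three contacts. So the space $\cN_k$ of necklaces with $k$ disks, modulo M\"obius transformations, is a manifold of dimension $2k-6$. The same holds for decorated necklaces, with three more dimensions for each added disk. We use the following case of the deformation theory of Bers \cite{Bers} and Marden \cite{Marden}.

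\begin{theorem}\label{tm:bers}
Let $\cD$ be a decorated necklace. View its two interstices as bordered Riemann surfaces with marked corners. The construction of Theorem \ref{tm:ab}(1) is a local diffeomorphism from the product of their reduced Teichm\"uller spaces to the space of decorated necklaces modulo M\"obius transformations.
\end{theorem}

Fix a necklace $x$ for the rest of this section, and a chart of $\cN_k$ around it. The Teichm\"uller space of $O$ has dimension $k-3$. Choose Beltrami coefficients $\mu_s$, depending linearly on $s\in\bR^{k-3}$ and supported in a compact subset of $O$, whose classes make up its tangent space.

Let $\cP$ be a packing over a necklace $x'$ close to $x$. Extend $\mu_s$ by zero to $\Omega_\cP$, and let $w_s$ be a normalized quasiconformal map with coefficient $\mu_s^\cP$. Define
$$\Lambda_\cP(s)=w_s(x')\in\cN_k .$$
The maps $\Lambda_\cP$ send a fixed ball $B\subset\bR^{k-3}$ about $0$ into our chart, and their $C^2$ norms are bounded independently of $\cP$. Indeed, a circle is determined by three of its points. For each point $z$, the map $s\mapsto w_s(z)$ extends holomorphically to a fixed complex ball, on which it stays uniformly close to $z$ \cite{AB}.

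The differential $d_0\Lambda_\cP$ is injective when $x'=x$. To see this, apply Theorem \ref{tm:bers} to the undecorated necklace: the coefficient $\mu_s^\cP$ is $G_x$-invariant, and its class on $O$ is non-zero for $s\neq0$.

\begin{definition}
A \emph{leaf} is an embedded open $(k-3)$-ball in $\cN_k$ parametrized by a restriction of $\Lambda_\cP$, where $\cP$ is a filling. Its \emph{size} is the number of disks of $\cP$.
\end{definition}

Each necklace on a leaf has the filling $w_s(\cP)$, which varies continuously along the leaf. In the language of Kleinian groups, a leaf is a piece of the graph of a skinning map; compare \cite{LZ}.

\subsection{Transversality for decorations}

We first control $d_0\Lambda_\cD$ when $\cD$ is a decoration, by a computation in the style of a Schiffer variation.

\begin{lemma}\label{lem:tilt}
Let $W_1,W_2\subset T_x\cN_k$ be subspaces of dimension $k-3$. There is a decoration $\cD$ of $x$ such that the image of $d_0\Lambda_\cD$ is complementary to both $W_1$ and $W_2$.
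\end{lemma}

\begin{proof}
Let $W_j^\perp\subset T_x^*\cN_k$ be the annihilator of $W_j$, and set
$$b_\cD(s,\xi)=\xi(d_0\Lambda_\cD(s)).$$
We want $b_\cD$ to be non-degenerate on $\bR^{k-3}\times W_j^\perp$ for $j=1,2$. Choose $\cD$ maximizing the sum of the two ranks, and let $I'$ be $I$ minus the added disks. It is connected.

\emph{Two quadratic differentials.} Choose three points on each circle of $x$, in the open arc bounding $O$. Let $\xi\in T_x^*\cN_k$, let $\mu$ be a $G_\cD$-invariant coefficient, and let $\bar\partial v=\mu$. The value of $\xi$ on the resulting motion of $x$ is a real linear function of the values of $v$ at the chosen points, and it vanishes on projective fields. By the Cauchy formula, it equals $\re\int_{\CP}\mu R$ for a rational quadratic differential $R$ with at most simple poles at those points. Unfolding the integral, it equals
\begin{equation}\label{eq:unfold}
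\re\int_{\Omega_\cD}\mu\,\psi_\xi,\qquad\text{where}\quad \psi_\xi=\sum_{\gamma\in G_\cD}\gamma^*R .
\end{equation}
Here a pull-back by an orientation-reversing map includes complex conjugation. The series converges in $L^1$ on $I'$ and near each point of an open side of $I$. So $\psi_\xi$ is holomorphic there, and by invariance it is real along the sides of $I$.

Next take $\mu=\mu_s^\cD$, in a coordinate with $\infty\in O$, and put
$$\phi_s(p)=\int_\bC\frac{\mu(z)}{(z-p)^4}\,dA(z)=-\frac{\pi}{6}\,v'''(p),\qquad p\in I'.$$
The coefficient $\mu$ vanishes on $I'$ and on its mirror images, so $v$ is holomorphic across the open sides of $I$. In a coordinate where a side is real, $v$ is real on it up to a quadratic polynomial. Thus the quadratic differential $\phi_s$ is also real along the sides of $I$.

\emph{Adding one disk.} Let $\cD'=\cD\cup\{D\}$, where $D$ has center $p\in I'$ and small radius $r$. The coefficient $\mu'=\mu_s^{\cD'}$ is $G_\cD$-invariant, and on $\Omega_\cD$ it differs from $\mu$ only in $D$. It is also invariant under the reflection $\iota(z)=p+r^2/\overline{(z-p)}$. Formula \eqref{eq:unfold} and a change of variables give
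$$b_{\cD'}(s,\xi)-b_\cD(s,\xi)=\re\int_D\mu'\psi_\xi
=r^4\,\re\int_{\bC\smallsetminus D}\frac{\mu'(z)\,\overline{\psi_\xi(\iota z)}}{(z-p)^4}\,dA(z).$$
In the last integral, $\mu'$ vanishes on $I'\smallsetminus D$. It agrees with $\mu$ outside $G_\cD\cdot D$, whose area tends to $0$ with $r$. By dominated convergence,
\begin{equation}\label{eq:variation}
b_{\cD'}(s,\xi)=b_\cD(s,\xi)+r^4\,\re\big(\phi_s(p)\overline{\psi_\xi(p)}\big)+o(r^4).
\end{equation}

\emph{Conclusion.} Suppose that $b_\cD$ is degenerate on $\bR^{k-3}\times W_j^\perp$. Take $s\neq0$ in its left kernel and $\xi\neq0$ in its right kernel.

If $\phi_s$ vanished on $I'$, we could subtract a projective field from $v$ so that $v=0$ on $\overline{I'}$. Then $v$ would vanish on an arc of each circle of $x$, contradicting the injectivity of $d_0\Lambda_\cD$.

If $\psi_\xi$ vanished on $I'$, then $\xi$ would annihilate all deformations supported in $I'$. Being in the right kernel, it also annihilates those supported in $O$. Every motion of $x$ extends to a motion of $\cD$, so Theorem \ref{tm:bers} would give $\xi=0$.

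Therefore $\phi_s/\psi_\xi$ is a non-zero meromorphic function on $I'$, and it is real along the sides of $I$. It cannot take only imaginary values, so $\re(\phi_s\overline{\psi_\xi})\neq0$ at some $p\in I'$. The leading term of the perturbation \eqref{eq:variation} is then non-zero on the product of the two kernels. Hence, for small $r$, the rank on $\bR^{k-3}\times W_j^\perp$ increases, while the other rank does not decrease. This contradicts the choice of $\cD$.
\end{proof}

\subsection{The effect of many small disks}

To turn a decoration into a filling we must add many disks. If they are all small, their combined effect is negligible.

\begin{lemma}\label{lem:small}
Let $\cD$ be a decoration of $x$, and let $\cD_n$ be decorated necklaces converging to $\cD$. Let $\cP_n\supset\cD_n$ be packings over the same necklaces, such that the largest diameter of a disk in $\cP_n\smallsetminus\cD_n$ tends to $0$. Then $d_0\Lambda_{\cP_n}\to d_0\Lambda_\cD$.
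\end{lemma}

\begin{proof}
Fix $s$, and let $v_n$ be normalized fields with $\bar\partial v_n=\mu_s^{\cP_n}$. After passing to a subsequence, $v_n\to v$ uniformly and weakly in $W^{1,4}$. The coefficient $\bar\partial v$ is $G_\cD$-invariant and equals $\mu_s$ on $O$. By Theorem \ref{tm:ab}(1), it suffices to show that it vanishes on the other interstice $I'$ of $\cD$.

Work in a coordinate with $\infty\in O$. Fix $a\in\bC$ and set $u_n=v_n-az$. On the interstices of $\cP_n$ other than the outer one, $u_n$ is holomorphic, so its Jacobian is non-negative. On the boundary of a disk $D\in\cP_n\smallsetminus\cD_n$, write $u_n=\sum_m c_me^{im\theta}$. A field tangent to the circle satisfies $c_{1-m}=-\overline{c_{1+m}}$, and a projective field only contributes to $c_0,c_1,c_2$. Hence $|c_{2-m}|=|c_m|$ for $m\geq3$, and
$$\int_D\Jac u_n=\pi\sum_m m|c_m|^2=\pi|c_1|^2+2\pi\sum_{m\geq2}|c_m|^2\geq0 .$$

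Let $\chi\geq0$ be smooth with compact support in $I'$. Its oscillation on each of these disks tends to $0$ uniformly, and $\Jac u_n$ is bounded in $L^1$. So $\liminf\int\chi\Jac u_n\geq0$. Jacobians are continuous, as distributions, under weak convergence in $W^{1,4}$. Therefore
$$|\partial v-a|^2-|\bar\partial v|^2\geq0\quad\text{almost everywhere on } I'.$$
This holds simultaneously for a countable dense set of values of $a$, which forces $\bar\partial v=0$ almost everywhere on $I'$.
\end{proof}

\subsection{Transverse leaves}

\begin{prop}\label{pr:leaf}
Let $M\subset\cN_k$ be a $C^1$ submanifold of dimension $k-3$ through $x$, and let $W\subset T_x\cN_k$ be a subspace of dimension $k-3$. There are a packing $\cE$ over $x$ and constants $C,\eps_0>0$ with the following property.

Suppose that $\eps\leq\eps_0$ and that an $\eps$-perturbation of $\cE$ is contained in a triangulated packing with $m$ disks. Then there are a leaf $L$ of size at most $m$ and a point $y\in L\cap M$ within $C\eps$ of $x$. Moreover, in the fixed chart, every line in $T_yL$ makes an angle at least $1/C$ with $T_xM$ and with $W$.
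\end{prop}

By Theorem \ref{tm:brooks}, the hypothesis is satisfied for every $\eps\leq\eps_0$, with some $m$.

\begin{proof}
Take the decoration $\cD$ given by Lemma \ref{lem:tilt} for $T_xM$ and $W$. Given $\delta>0$, lay chains of small disks along a fine grid in $I$. This enlarges $\cD$ to a packing $\cE$ in which the new disks, and all the interstices contained in $I$, have diameter less than $\delta$.

From the triangulated packing in the statement, delete the disks lying in the outer interstice of the perturbed necklace. We obtain a filling $\cP$ with $\Lambda_\cP(0)$ within $O(\eps)$ of $x$. It contains an $\eps$-perturbation of $\cD$, and its other disks have diameter at most $\delta+2\eps$. By Lemma \ref{lem:small}, we can fix $\delta$ and $\eps_0$ so that $d_0\Lambda_\cP$ is always as close to $d_0\Lambda_\cD$ as we wish.

Consider the map $(y,s)\mapsto y-\Lambda_\cP(s)$ on $M\times B$. Its value at $(x,0)$ is $O(\eps)$, and its differential there has uniformly bounded inverse. By the uniform $C^2$ bound on $\Lambda_\cP$, its differential has a modulus of continuity independent of $\cP$. After decreasing $\eps_0$, the inverse function theorem gives a zero $(y,s)$ within $O(\eps)$ of $(x,0)$. The image under $\Lambda_\cP$ of a small ball about $s$ is the required leaf.
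\end{proof}

\section{An effective form of Brooks' theorem}

\begin{theorem}\label{tm:effective}
For every packing $\cE$ in $\CP$ there is a constant $C$ such that for each $\eps\in(0,1/2)$, some $\eps$-perturbation of $\cE$ is contained in a triangulated packing with at most $C\log(1/\eps)$ disks.
\end{theorem}

Brooks fills a quadrilateral by a continued fraction algorithm, which is slow when a partial quotient is large. We use Proposition \ref{pr:leaf} instead, so as to keep the successive quadrilaterals in a compact family.

\subsection{Reducing a quadrilateral}

Let $Q$ be the inner interstice of a necklace with four disks. A \emph{crossing disk} is a disk in $\overline Q$ tangent to two opposite sides and disjoint from the other two. A \emph{reduction} of $Q$ is a finite packing in $\overline Q$ that cuts $Q$ into triangles and one quadrilateral, again bounded by a necklace. A reduction is \emph{stable} if it extends to a continuous family of reductions of all nearby quadrilaterals. A composition of stable reductions is stable.

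\begin{lemma}\label{lem:cut}
Let $D$ be a crossing disk, cutting $Q$ into $Q'$ and $Q''$. After an arbitrarily small displacement of $D$, there is a stable reduction of $Q$ to $Q''$.
\end{lemma}

\begin{proof}
Slide $D$ along the two sides that it touches. By Lemma \ref{lem:elementary}(2), the necklace around $Q'$ describes an immersed curve $M$ in $\cN_4$. By Proposition \ref{pr:leaf} and Theorem \ref{tm:brooks}, this curve crosses a leaf transversally at a point as close as we wish to the initial one. At that point $Q'$ can be filled. The transverse intersection persists, and varies continuously, when $Q$ is perturbed.
\end{proof}

Let $x_*$ be the necklace formed by the unit disks centered at $\pm11/10$ and the two disks centered at $\pm i/2$ that are tangent to both. Its bounded interstice has a crossing disk, with center $0$ and radius $1/10$. Fix a small compact neighborhood $U$ of $x_*$ in $\cN_4$ all of whose members have a crossing disk.

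\begin{lemma}\label{lem:reduce}
If $Q$ has a crossing disk, then it has a stable reduction to a quadrilateral whose necklace lies in the interior of $U$ and consists of four new disks.
\end{lemma}

\begin{proof}
Call the four disks $D_1,\dots,D_4$, with the crossing disk tangent to $D_1$ and $D_3$. Making $\partial D_1$ and $\partial D_3$ concentric, we see that the crossing disk can slide until it almost touches $D_2$. By Lemma \ref{lem:cut}, we may replace $D_4$ by such a disk $D_4'$.

Magnify the narrowest part of the gap between $D_2$ and $D_4'$. In a suitable coordinate, these two disks are as close as we wish to the half-planes $\{\im z\geq1\}$ and $\{\im z\leq-1\}$, while $D_1$ and $D_3$ are far away. Two applications of Lemma \ref{lem:cut} replace $D_1$ and $D_3$ by disks close to the unit disks centered at $\pm11/10$. The other two disks of $x_*$ are disjoint and lie in the strip $|\im z|<1$. Two more applications replace $D_2$ and $D_4'$ by disks close to them.
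\end{proof}

By compactness, $U$ is covered by finitely many compact sets, on each of which the reductions of Lemma \ref{lem:reduce} form one continuous family. We call these the \emph{standard reductions}. They use a bounded number of disks and lead from $U$ back into $U$.

\subsection{A bound on the area}

Enlarge $\cE$ so that its interstices are triangles and quadrilaterals. In a quadrilateral, grow a disk from a corner, tangent to the two sides at that corner, until it meets another side. If it then touches all four sides, it cuts the quadrilateral into triangles. Otherwise it touches exactly three, and it can replace the middle one, leaving two triangles and a smaller quadrilateral.

A new disk is disjoint from the opposite disk of the new quadrilateral. The same pair of opposite sides can be kept for only finitely many steps, as one sees by making them concentric or parallel. So after finitely many steps the quadrilateral has either disappeared or is bounded by a necklace. In the second case, take one more growing disk. Either it touches all four sides, or sliding it slightly gives a crossing disk.

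By Lemma \ref{lem:reduce}, we thus obtain a packing $\cE_0\supset\cE$ whose interstices are triangles and quadrilaterals with necklace in $U$. Choose the coordinate so that $\infty$ lies in a triangle of $\cE_0$. Construct $\cE_{n+1}$ from $\cE_n$ by applying a standard reduction to each quadrilateral. Then $\cE_n$ has $O(n)$ disks. Write $G_n=G_{\cE_n}$, and let $A_n$ be the $G_n$-orbit of the union of the quadrilaterals of $\cE_n$. The sets $A_n$ avoid the triangle containing $\infty$, so they lie in a fixed bounded subset of $\bC$.

The following estimate is in the spirit of He's for hexagonal packings \cite{He}.

\begin{lemma}\label{lem:area}
There is $\lambda<1$ such that $\area(A_{n+1})\leq\lambda\area(A_n)$ for all $n$.
\end{lemma}

\begin{proof}
For a quadrilateral $Q$ of $\cE_n$, let $F_Q$ be the union of the new disks and of the closed new quadrilateral inside it. Let $T_Q$ be the inscribed disk of one of the new triangles. The set $A_{n+1}$ is $G_n$-invariant and avoids the triangles of $\cE_{n+1}$. Up to measure zero, it is therefore contained in the union of the sets $\gamma F_Q$, $\gamma\in G_n$.

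Let $\hat Q$ be the union of $Q$, its open sides, and its mirror images in the four sides. This open set contains the compact set $F_Q\cup T_Q$, which avoids the corners of $Q$. It contains no point of the orbit $G_n\cdot\infty$.

Use a M\"obius map to bring $Q$ into a normalized position close to $x_*$. In this position, the set $F_Q\cup T_Q$ is uniformly bounded and stays a definite distance from the complement of $\hat Q$, and $T_Q$ has definite area. This is because the standard reductions form finitely many compact families. Read in this position, an element $\gamma\in G_n$ has its pole outside $\hat Q$. The norm of its derivative is either constant or proportional to the inverse square of the distance to the pole, so it varies by a bounded factor on $F_Q\cup T_Q$. Hence $\area(\gamma F_Q)\leq C\area(\gamma T_Q)$ with $C$ uniform, and
$$\area(\gamma F_Q)\leq\frac{C}{C+1}\area(\gamma Q).$$
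Summing over $\gamma$ and $Q$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{tm:effective}}

In the tangency graph of $\cE_n$, add a vertex of degree four in each quadrilateral face. Koebe's theorem gives a triangulated packing with this nerve, and it has $O(n)$ disks. Let $\cE_n'$ be the subpacking corresponding to $\cE_n$.

Each quadrilateral of $\cE_n'$ contains a disk tangent to all four sides. Such configurations form a compact family. Indeed, we can normalize the inscribed disk to be $\{\im z\leq0\}$ and one of the four disks to be $\{\im z\geq2\}$. Its two neighbors are then unit disks, centered at $\pm a+i$ after a translation, and the fourth disk has radius $a^2/4$. Disjointness of the interiors forces $1\leq a\leq2$.

So the conformal moduli of the quadrilaterals of $\cE_n'$ are bounded above and below, as are those of $\cE_n$. Map each triangle of $\cE_n$ conformally, and each quadrilateral $K$-quasiconformally, to the corresponding interstice of $\cE_n'$, respecting the corners. Here $K$ is independent of $n$. By Theorem \ref{tm:ab}, these maps extend to a $K$-quasiconformal map $h_n$ of $\CP$ sending $\cE_n$ to $\cE_n'$, whose coefficient $\nu_n$ vanishes almost everywhere outside $A_n$.

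Normalize $\cE_n'$ so that $h_n(z)=z+O(1/z)$ at infinity. The standard estimate for the Beltrami equation \cite{AB} gives $p=p(K)>2$ such that
$$\sup_{z\in\bC}|h_n(z)-z|\leq C\|\nu_n\|_{L^p}\leq C\area(A_n)^{1/p}.$$
By Lemma \ref{lem:area}, $h_n(\cE)$ is an $O(\lambda^{n/p})$-perturbation of $\cE$. Taking $n$ to be a large multiple of $\log(1/\eps)$ proves the theorem. \qed

\section{From the sphere to projective surfaces}

\subsection{A decomposition into necklaces}

Let $\sigma$ be a projective structure on a connected surface, closed or not. Take the cell decomposition dual to a fine, locally finite, smooth triangulation, so that each closed cell lies in a projective chart. Its vertices are trivalent.

We assign to each cell an adjacent cell, its \emph{parent}, so that there are no cycles and every cell has finitely many descendants. On a closed surface we use a rooted spanning tree of the dual graph, and the root is the only cell without a parent. On a non-compact surface every cell can be given a parent. To do so, exhaust the dual graph by finite sets $\emptyset=F_0\subset F_1\subset\cdots$ whose complements have only infinite components. For a cell in $F_{n+1}\smallsetminus F_n$, take the next cell on a shortest path that avoids $F_n$ and leaves $F_{n+1}$.

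Put a small disk at each vertex of the decomposition. Along each edge, join the two vertex disks by a non-empty chain of small disks, each tangent to the next, with no other contacts. The disks around each cell then form a necklace in its chart, and each disk has at most three contacts. A chain can be given as many disks as we wish.

The \emph{gate} of a cell is the chain separating it from its parent, not including the two vertex disks at its ends. We require that if the gate has $j$ disks and the rest of the necklace has $m$ disks, then
\begin{equation}\label{eq:gate}
j\geq m-2.
\end{equation}
To arrange this, first choose the chains that are not gates, and then choose the gate of each cell after the gates of its children.

\subsection{Filling the cells that have a parent}

Let $c$ be a cell with a parent, and let its necklace have $k=j+m$ disks. We define two subspaces of the tangent space of $\cN_k$ at this necklace:
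\begin{itemize}
\item $V_c$ consists of the motions in which only the disks of the gate move;
\item $V_c'$ consists of the motions in which the gate and its two end disks are stationary.
\end{itemize}
By Lemma \ref{lem:elementary}, a chain of $j$ disks between two fixed disks has $3j-(j+1)$ degrees of freedom, and none is lost modulo M\"obius transformations. With \eqref{eq:gate}, this gives
$$\dim V_c=2j-1\ \geq\ k-3\ \geq\ 2m-5=\dim V_c'.$$

\begin{lemma}\label{lem:cells}
After small displacements of the gates, with $\sigma$ unchanged, the necklace of every cell $c$ with a parent lies on a leaf $L_c$ such that, at this necklace,
$$TL_c+V_c=T\cN_k,\qquad TL_c\cap V_c'=0 .$$
\end{lemma}

\begin{proof}
Treat each cell after its descendants. Let $M$ be a $(k-3)$-dimensional family of necklaces obtained by moving only the gate of $c$, and let $W\supset V_c'$ have dimension $k-3$. Apply Proposition \ref{pr:leaf} and Theorem \ref{tm:brooks} with $\eps$ small. This moves the necklace onto a leaf. The lower bound on the angles is independent of $\eps$, and $V_c,V_c'$ depend continuously on the necklace, so the two conditions hold. A small displacement creates no new contact. It affects only $c$ and its parent, which has not yet been treated.
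\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:open}]
Every cell has a parent, so by Lemma \ref{lem:cells} every necklace has a filling. Together these fillings form a locally finite triangulated packing of $\sigma$.
\end{proof}

\subsection{Proof of the main result}

Let $\sigma\in N\subset\cC$ be as in Theorem \ref{tm:main}. Replacing $N$ by a submanifold, we may assume that $\dim N=6g-6$. Take the configuration of vertex disks and chains given by Lemma \ref{lem:cells}. Let $k_c$ be the number of disks around the cell $c$, and $k_0$ the number around the root.

Let $Z$ be the space of nearby pairs consisting of a structure $\sigma'\in N$ and a configuration of disks in $\sigma'$ with the same tangencies, such that the necklace of each cell $c$ other than the root lies on $L_c$. We choose developing maps depending smoothly on $\sigma'$, and parametrize a disk by the developed image of one of its lifts.

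\begin{lemma}\label{lem:dimension}
Near the given configuration, $Z$ is a $C^1$ manifold of dimension $k_0-3$.
\end{lemma}

\begin{proof}
Suppose there are $n_0$ disks, $n_1$ tangencies and $n_2$ cells. We have $6g-6+3n_0$ unknowns. The $n_1$ tangency equations are independent by Lemma \ref{lem:elementary}(1).

Each cell $c$ other than the root imposes $k_c-3$ further equations. Since $TL_c+V_c=T\cN_{k_c}$, their first variations can be prescribed by moving the gate of $c$. This preserves the tangencies and disturbs only the parent of $c$. Working towards the root, we see that all the equations are independent.

Finally, $n_0-n_1+n_2=2-2g$ and $\sum_ck_c=2n_1$, where the sum is over all cells. Hence
$$6g-6+3n_0-n_1=\sum_c(k_c-3),$$
and subtracting the terms of the cells other than the root leaves $k_0-3$.
\end{proof}

\begin{lemma}\label{lem:immersion}
The map $Z\to\cN_{k_0}$ recording the necklace of the root is an immersion at the given configuration.
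\end{lemma}

\begin{proof}
Consider a tangent vector in the kernel. Suppose that the necklace of the parent of $c$ has zero velocity modulo M\"obius transformations. The gate of $c$ and its end disks belong to that necklace, so the velocity of the necklace of $c$ lies in $V_c'$. It also lies in $TL_c$, so it is zero. By induction from the root, every necklace has zero velocity modulo M\"obius transformations.

Thus each developed necklace of the universal cover moves by a projective vector field. Adjacent necklaces share at least three consecutive disks, so all these fields agree by Lemma \ref{lem:elementary}(2). After subtracting this common field, every developed disk is stationary. By Lemma \ref{lem:elementary}(2) again, the holonomy is stationary. Since the holonomy map is a local diffeomorphism, the projective structure is stationary.

The remaining variation of the developing map is a projective field that commutes with the holonomy. It vanishes because the holonomy is non-elementary. So the disks are stationary on $S$, and the tangent vector is zero.
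\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:main}]
By Lemmas \ref{lem:dimension} and \ref{lem:immersion}, a neighborhood in $Z$ of the given configuration is mapped diffeomorphically onto a $C^1$ submanifold $M\subset\cN_{k_0}$ of dimension $k_0-3$. Apply Proposition \ref{pr:leaf} to $M$, with any $W$, and apply Theorem \ref{tm:effective} to the resulting packing $\cE$. For each small $\eps$, we obtain a necklace $y\in M$, within $O(\eps)$ of the original one, that has a filling with $O(\log(1/\eps))$ disks.

The corresponding point of $Z$ gives a structure $\sigma'\in N$ with $d(\sigma,\sigma')=O(\eps)$. Its root cell is filled by the filling of $y$. Each other cell has its necklace on the fixed leaf $L_c$, and so is filled by a number of disks independent of $\eps$. This is a triangulated packing of $\sigma'$ with $O(\log(1/\eps))$ disks. Replacing $\eps$ by a small constant multiple of $\eps$ finishes the proof.
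\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Proposition \ref{pr:sharp}]
(1) There are countably many nerves up to isotopy. By \cite[Theorem 1.1]{BW}, each $\cC_\tau$ is a manifold of dimension $6g-6$ and $\Pi_1$ is smooth. The translate $N+a$ meets $\Pi_1(\cC_\tau)$ only if $a$ lies in the image of the difference map $\cC_\tau\times N\to\bR^{12g-12}$. This is a $C^1$ map from a manifold of smaller dimension, so its image has measure zero.

(2) For some $b=b(g)>1$, there are at most $b^n$ triangulations of $S$ with at most $n$ vertices, up to homeomorphism \cite{BC}. By Thurston's uniqueness theorem, each gives one point of moduli space. So a compact subset of the Fuchsian locus contains $O(b^n)$ structures packed by at most $n$ disks. The balls of radius $b^{-n}$ about them have total volume $O(b^{n-(6g-6)n})$ in the Fuchsian locus, and this is summable.

By the Borel--Cantelli lemma, almost every Fuchsian $\sigma$ is at distance at least $b^{-n}$ from all these structures once $n$ is large. For small $\eps$, a packing with $n$ disks within $\eps$ of $\sigma$ must then satisfy $b^{-n}\leq\eps$.
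\end{proof}

\section{Proof of Theorem \ref{tm:limit}}\label{sc:limit}

Let $\cP_n$ be the packing of $X_n$ with nerve $\tau_n$.

\subsection{Limits lie in the fiber}

\begin{lemma}\label{lem:upper}
Suppose that, along a subsequence, $(\sigma_n,\cP_n')\in\cC_{\tau_n}$ and $\sigma_n\to\sigma$. Then $f(\sigma)=X$.
\end{lemma}

\begin{proof}
We adapt the argument of \cite{HS2}. Fix a Riemannian metric on $S$, and represent $X_n$ and $\sigma_n$ by structures converging smoothly. Let $h_n:S\to S$ be a homeomorphism isotopic to the identity that sends $\cP_n$ to $\cP_n'$ and is M\"obius on each interstice.

For a curve $\gamma$, let $\ell_n(\gamma)$ be the length of the image of its part in the interstices, plus the sum of the diameters of $h_n(D)$ over the disks $D\in\cP_n$ that meet $\gamma$. This bounds the diameter of $h_n(\gamma)$.

\emph{Equicontinuity.} There is $\rho>0$ such that a disk of $\sigma_n$ with diameter at most $\rho$ has area comparable to its squared diameter, uniformly in $n$. A larger disk contains one of diameter $\rho$, so $\cP_n'$ has a bounded number of larger disks. Call the corresponding disks of $\cP_n$ exceptional.

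In a projective chart of $X_n$, consider the circles $\gamma_t$ of radius $t\in[\delta,\sqrt\delta]$ about a point. Let $J$ be the set of radii for which $\gamma_t$ avoids the exceptional disks. For fixed small $\delta$ and large $n$, the set $J$ carries at least half of the measure $dt/t$. The Cauchy--Schwarz inequality, applied to the interstices and to the disks, gives
$$\int_J\ell_n(\gamma_t)\,\frac{dt}{t}\leq C\sqrt{\log(1/\delta)} .$$
So some $h_n(\gamma_t)$ has diameter $O(1/\sqrt{\log(1/\delta)})$. Since $S$ is not a sphere, the topological disk that it bounds has comparable diameter.

The maps $h_n$ are therefore equicontinuous. In particular the disks of $\cP_n'$ become uniformly small, and the same argument applies to $h_n^{-1}$. A subsequence converges uniformly to a homeomorphism $h$ homotopic to the identity.

\emph{Regularity.} Work in converging projective charts on both sides. Integrate $\ell_n$ over the horizontal segments of a closed square $R$, and over the vertical ones. Using the Cauchy--Schwarz inequality and letting $n\to\infty$, we find that the total variation of $h$ on $R$ is at most $C\sqrt{\area(R)\area(h(R))}$. Summing over dyadic squares gives a bound of the same form for open sets. So the derivative of $h$ is absolutely continuous, and $h\in W^{1,1}_{\rm loc}$. By the Gehring--Lehto theorem \cite{GL}, $h$ is differentiable almost everywhere.

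\emph{Conformality.} Suppose that $\bar\partial h\neq0$ at a point of differentiability. Choose a non-constant complex affine map $A$ that agrees with $h$ at this point and has derivative close to $\partial h$. Then $h-A$ has degree $-1$ at $0$ on a small disk $\Delta$. For large $n$ the same holds for $h_n-A$, which moreover has no zero on the disks and interstices of $\cP_n$ meeting $\partial\Delta$. As $h_n$ is piecewise smooth on the circles of $\cP_n$, a small translation of $A$ ensures that there is no zero on these circles.

The degree is now a sum over the interstices and disks contained in $\Delta$. An interstice contributes a non-negative amount because $h_n-A$ is holomorphic there. So does a disk, by the circle index lemma \cite{HS1} applied to $A^{-1}\circ h_n$: a fixed-point-free orientation-preserving homeomorphism between two round circles has non-negative fixed point index. This is a contradiction.

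Thus $\bar\partial h=0$ almost everywhere. By Weyl's lemma $h$ is conformal, and $f(\sigma)=X$.
\end{proof}

\subsection{Every point of the fiber is a limit}

Let $\sigma\in f^{-1}(X)$. Let $s_0$ be the Fuchsian section of $f$ and $s_1$ a smooth section with $s_1(X)=\sigma$. Set $s_t=(1-t)s_0+ts_1$. Given a small closed ball $B\subset\cT$ about $X$, define
$$Y_n=\{(t,X',\cP)\mid t\in[0,1],\ X'\in B,\ (s_t(X'),\cP)\in\cC_{\tau_n}\}.$$
It is enough to show that $Y_n$ has a point with $t=1$ for all large $n$, since $B$ is arbitrary.

The set $Y_n$ is compact because $f\circ\Pi_1:\cC_{\tau_n}\to\cT$ is proper \cite{SY}. By Lemma \ref{lem:upper}, for large $n$ it has no point with $X'\in\partial B$. We also take $n$ so large that $X_n$ is in the interior of $B$.

If $\tau_n$ has $n_0$ vertices, then it has $n_1=3n_0+6g-6$ edges. Triples consisting of $t$, $X'$ and $n_0$ disks of $s_t(X')$ form a manifold of dimension $n_1+1$. Near $Y_n$, the tangency conditions along the edges of $\tau_n$ define a smooth map $F$ from this manifold to $\bR^{n_1}$. A nearby solution of $F=0$ is again a packing with nerve $\tau_n$, since disjoint disks stay disjoint and triangles persist. So $Y_n$ is the zero set of $F$ in a compact neighborhood of $Y_n$.

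At $t=0$ there is exactly one zero, namely $(X_n,\cP_n)$. It is non-degenerate. Indeed, a vector in the kernel of the differential gives a variation of the hyperbolic radii that preserves the angle sum at each vertex, and the Jacobian of the angle sums with respect to the radii is strictly diagonally dominant \cite[Section 13.7]{Thurston}. The radii determine the surface and the packing, so the vector is zero.

By Sard's theorem, the preimage under $F$ of a generic value close to $0$ is a compact one-dimensional manifold with boundary over $t=0$ and $t=1$. Exactly one boundary point lies over $t=0$, so at least one lies over $t=1$. Letting the value tend to $0$ gives a point of $Y_n$ with $t=1$. Together with Lemma \ref{lem:upper}, this proves Theorem \ref{tm:limit}. \qed

\end{document}
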